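\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}

\title{The spacing of the entries in the multiplication table}
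\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Ford, consecutive distinct entries of the $N$-by-$N$ multiplication table are on average about $(\log N)^{\delta}(\log\log N)^{3/2}$ apart, where $\delta\approx 0.086$. We prove, unconditionally, that the pair correlation of the entries at this scale converges to that of a Poisson process, everywhere in the bulk of the table. Thus the number of entries in a random interval of this length has variance asymptotic to its mean. It follows that almost all intervals contain the expected number of entries as soon as the ratio of their length to the mean spacing tends to infinity.

The proof exchanges small prime factors of an entry for nearby primes. This turns the pair correlation into a bilinear form whose matrix behaves like a random submatrix of an explicit one.
\end{abstract}

\maketitle
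\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction and setup}

\section{Introduction}

\subsection{Main result and history}
Let
\[ \cM=\cM(N):=\{ab: a,b\in\mathbb{N},\ a,b\le N\} \]
be the set of distinct entries of the multiplication table. Erd\H{o}s \cite{Erd} showed that $|\cM|=N^2(\log N)^{-\delta+o(1)}$, where $\delta=1-\frac{1+\log\log2}{\log 2}$. Following work of Tenenbaum \cite{Ten}, Ford \cite{For} proved that
\begin{equation}\label{ford}
|\cM|\asymp N^2(\log N)^{-\delta}(\log\log N)^{-3/2}.
\end{equation}
Green and Sawhney \cite{GS} have recently obtained an asymptotic formula in the model problem of permutations fixing a $k$-set, and have announced one for $|\cM|$.

These results say how many entries there are. This paper is about how the entries are spaced. Ford's work gives the order of magnitude of the number of entries in intervals of length $N^2/(\log N)^{10}$, but by \eqref{ford} neighbouring entries are only about $(\log N)^{0.086}$ apart. The natural guess is that at this scale $\cM$ looks like a Poisson process. We prove that this guess is correct for the pair correlation.

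The density of $\cM$ varies across $[1,N^2]$, so gaps have to be measured in local units. Fix $\eps\in(0,\frac12)$. We call an interval $J=J_N\subset[\eps N^2,(1-\eps)N^2]$ \emph{admissible} if
\[ N^2(\log\log N)^{-1/10}\le |J|=o(N^2), \]
and we write $g:=|J|/|\cM\cap J|$ for the mean spacing of the entries in $J$. As one would expect, $g\asymp(\log N)^{\delta}(\log\log N)^{3/2}$ (see Lemma \ref{regular}).

\begin{theorem}\label{main}
Let $J$ be admissible and fix $\lambda>0$. Then, as $N\to\infty$,
\[ \#\{(n,n')\in(\cM\cap J)^2: 0<n'-n\le\lambda g\}=(\lambda+o(1))\,|\cM\cap J|. \]
\end{theorem}

Some comments are in order.

\begin{enumerate}
\item There is no averaging over $N$ and no unproved hypothesis. For comparison, the Poisson laws of Gallagher \cite{Gal} for primes, of Freiberg, Kurlberg and Rosenzweig \cite{FKR} for sums of two squares, and of Heimrath \cite{Hei} for binary quadratic forms assume conjectures of Hardy--Littlewood type.

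\item It is essential that each entry is counted once. Counting with multiplicity leads to the determinant equation $cd-ab=h$, which is classical. That count is dominated by a vanishing proportion of the entries, namely those with about $2\log\log N$ prime factors. We use it only to discard exceptional sets.

\item We neither use nor prove an asymptotic formula for $|\cM|$. Any oscillating factor of the kind found in \cite{GS} is absorbed into $g$.

\item We expect that all the higher correlations are Poissonian too, so that the gaps are exponentially distributed. We have not been able to prove this, since our method is bilinear in an essential way. Nor does it treat a single fixed difference $n'-n$.
\end{enumerate}

\subsection{Short intervals}
Theorem \ref{main} can be restated as a variance formula.

\begin{corollary}\label{variance}
Let $J$ be admissible and fix $\lambda>0$. Then
\[ \frac1{|J|}\int_J\big(|\cM\cap(x,x+\lambda g]|-\lambda\big)^2\,\mathrm{d}x=\lambda+o(1). \]
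\end{corollary}

\begin{corollary}\label{short}
Suppose that $H/\big((\log N)^{\delta}(\log\log N)^{3/2}\big)\to\infty$. Then $(x,x+H]$ contains an entry for all $x\in[0,N^2]$ outside a set of measure $o(N^2)$. If $J$ is admissible and $H=o(|J|)$, then $(x,x+H]$ contains $(1+o(1))H/g$ entries for all $x\in J$ outside a set of measure $o(|J|)$.
\end{corollary}

By \eqref{ford}, almost all intervals of length $o(g)$ are empty. By Corollary \ref{variance}, the standard deviation of the count is still comparable to its mean when the length is $\asymp g$.

Corollary \ref{short} is an analogue for $\cM$ of the theorem of Matom\"aki and Radziwi\l\l{} \cite{MR}. That theorem has been extended to sparsely supported and to divisor-bounded multiplicative functions \cite{Man,MR2,Sun}, and to integers with a given number of prime factors \cite{Gou}. The indicator function of $\cM$ is not multiplicative. More seriously, the mean value estimates in these arguments have errors at least as large as the diagonal term, and in Corollary \ref{variance} the diagonal term is the answer.

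\subsection{Notation}\label{notation}
From now on $\eps,\lambda$ are fixed, $J$ is admissible and $N$ is large. Implied constants may depend on $\eps$ and $\lambda$. We write
\[ X=N^2,\qquad L=\log X,\qquad \ell=\log L,\qquad G=L^{\delta}\ell^{3/2},\qquad \alpha=1/\log 2. \]
With $Q(x):=x\log x-x+1$ we have $\delta=Q(\alpha)$, and by convexity
\begin{equation}\label{convex}
Q(x)\ge\delta+(x-\alpha)\log\alpha.
\end{equation}
The letter $p$ denotes a prime, $x^+=\max(x,0)$, and random variables are in bold. Distances between probability laws are in total variation.

\emph{Windows.} Let $x_0$ be the left endpoint of $J$, and set $T:=x_0/(\lambda g)$ and $T_0:=L^{20}$. Lemma \ref{regular} will show that $T\asymp X/G$. For a finite set $E\subset\mathbb{N}$ and a function $f$ on $\R$, put
\[ A_E(u):=\#\{n\in E: u<\log n\le u+1/T\},\qquad \ol f(u):=T_0\int_{|w|\le 1/(2T_0)}f(u+w)\,\mathrm{d}w. \]
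Norms and inner products of functions on $\R$ are those of $L^2(\R)$ unless indicated otherwise. Thus $\|A_E\|_1=|E|/T$ and
\begin{equation}\label{kernel}
\langle A_E,A_{E'}\rangle=\frac1T\sum_{n\in E,\,n'\in E'}\big(1-T|\log(n/n')|\big)^+.
\end{equation}
The map $f\mapsto\ol f$ is a self-adjoint contraction.

\emph{Parameters and blocks.} We fix
\[ K=100,\qquad \eta=\ell^{-200},\qquad t=\lceil\ell^{50000}\rceil,\qquad B_0=\ell^2,\qquad B_1=t^5. \]
The \emph{blocks} are the sets of primes in the intervals $(e^{i\eta},e^{(i+1)\eta}]$, $i\in\mathbb{N}$. Let $\cR_1,\cR_2,\cR_3$ be the unions of the blocks whose intervals lie inside
\[ (t^{1000},L^{1/10000}],\qquad (e^{\ell^2},e^{\ell^{100}}],\qquad (e^{L^{7/10}},X^{1/10}] \]
respectively. Only these blocks will be used. Each of them has $\sum_{p\in\cP}1/p\ll\eta$, and so
\begin{equation}\label{blocksum}
\sum_{\cP}\Big(\sum_{p\in\cP}\frac1p\Big)^2\ll\eta\ell.
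\end{equation}
By the prime number theorem in short intervals \cite{Hux}, a block $\cP\subset\cR_1$ with least element $P$ satisfies
\begin{equation}\label{blocksize}
t^{999}\le P/t\le|\cP|\le P.
\end{equation}

\section{Heuristic explanation and outline}

A typical entry has about $\alpha\ell$ prime factors (see \cite{For}, or \cite[Section 2]{GS} for the permutation model). A sieve shows that the small prime factors of nearby integers are independent. This does not settle the matter, because membership of $\cM$ depends on the size of every prime factor to within a constant multiple, including the largest ones.

What we use instead is that an entry usually remains an entry when a prime factor is replaced by another prime from the same block. So $\cM$ is nearly a disjoint union of sets $\{sm:s\in\cS,\ m\in F\}$. Here $\cS$ consists of the products of $K$ small primes from $K$ given blocks, and we know very little about $F$. For two such sets we must count the solutions of $sm-s'm'=O(G)$. These are the edges between $F$ and $F'$ in a certain bipartite graph. In logarithmic coordinates it is a Cayley graph, and its eigenvalues are Dirichlet polynomials. The few large eigenvalues can be handled by the method of \cite{MR}. However, $F$ and $F'$ are too sparse for a bound on the other eigenvalues to be of any use.

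We therefore restrict the graph to a set $\cU\supset F\cup F'$ which is defined by a sieve condition and behaves like a random set. We also cut the graph into finite pieces, whose vertices lie near the points $Y/v$, where $v$ is a product of about $t$ primes from each of the $2K$ blocks. A piece has $e^{O(t\ell)}$ vertices, so its norm is controlled by moments of order $t^{O(1)}$. The sieve supplies this much independence if we allow $\cU$ to be denser than $\cM$ by a factor $t^{O(1)}$. The exponent in this loss does not depend on $K$. On the other hand, there are about $t^K$ ways to choose $s\mid v$, and the theory of random submatrices converts this into a gain of $t^{K/2}$. When $K$ is large, the gain exceeds the loss.

The use of dilations to study correlations goes back to Tao \cite{Tao}, and trace methods for the resulting graphs to Helfgott and Radziwi\l\l{} \cite{HR} and Pilatte \cite{Pil}. The idea of dilating by a long list of primes, and gaining from the choice of which ones to exchange, is taken from \cite{OAI}. See also Walsh \cite{Wal}, who applies dilation graphs to shifted convolutions of divisor functions. In those papers the randomness comes from congruences to the dilating primes themselves. Here it comes from a sieve by other primes, which lets us replace the combinatorics of closed walks by estimates for random submatrices in the style of \cite{RV,Tro1}. We do not use any theorem from \cite{HR,OAI,Pil,Tao,Wal}.

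Sections \ref{sec-long}, \ref{sec-sieve} and \ref{sec-linear} collect the background material. In Section \ref{sec-good} we pass to a subset of $\cM$ which is exactly invariant under the exchange of certain primes. Section \ref{sec-dirichlet} treats the large eigenvalues, Section \ref{sec-decouple} contains the main argument, and Section \ref{sec-final} deduces the results stated above.

\part{Background material}

\section{Entries in long intervals}\label{sec-long}

We need the following case of Ford's theorem.

\begin{lemma}\label{fordlem}
Suppose that $x\asymp X$, $y\asymp N$, $y\le\sqrt x$ and $XL^{-9}\le\Delta\le x$. The number of $n\in(x-\Delta,x]$ with a divisor in $(y,ye^{\beta}]$ is $\asymp\Delta/G$ if $\beta\asymp1$. It is $\ll\beta^{1/2}\Delta/G$ if $\ell^{-200}\le\beta\le\frac12$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2]{For} we may take $\Delta=x$. The first statement is then \cite[Corollary 2]{For}. For the second, write $\beta=(\log y)^{-b}$. By \cite[Theorem 1(v)]{For} the count is
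\[ \asymp x\log(1/\beta)\,\ell^{-3/2}(\log y)^{-Q(\alpha+\alpha b)}. \]
Now use \eqref{convex} and the fact that $\alpha\log\alpha>\frac12$.
\end{proof}

The \emph{logarithmic length} of an interval with endpoints $x<x'$ is $\log(x'/x)$.

\begin{lemma}\label{regular}
We have $g\asymp G$. Moreover $|\cM\cap J_1|=(1+o(1))|J_1|/g$, uniformly for intervals $J_1\subset J$ of logarithmic length $1/T_0$.
\end{lemma}

\begin{proof}
Every entry in $J$ has a divisor in $(\eps N/2,N]$. Conversely, if $yN$ is the right endpoint of $J$, then every $n\in J$ with a divisor in $(y,(1+\eps)y]$ is an entry. So Lemma \ref{fordlem} gives $g\asymp G$.

Let $\beta=o(1)$ be the logarithmic length of $J$, and let $J_1,J_2\subset J$ have logarithmic length $1/T_0$. We claim that for any real $N_1\ge 1$,
\begin{equation}\label{move}
|\cM(N_1)\cap J_1|\le(1+o(1))|\cM(N_1e^{\beta})\cap J_2|+O(|J_1|L^{-1/2}).
\end{equation}
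Write $n\in\cM(N_1)\cap J_1$ as $pm$, where $p$ is its largest prime factor. Discard the $n$ with $p\le e^{\sqrt L}$, of which there are $O(Xe^{-\sqrt L/2})$. Discard also those of the form $pp_1k$ with $p/2\le p_1\le p$. Summing over $p$ and then over $p_1$ by the prime number theorem, we see that these number
\[ \ll\sum_{k\ll Xe^{-2\sqrt L}}\frac{|J_1|}{k\log^2(X/k)}\ll|J_1|L^{-1/2}. \]
If $m$ arises from one of the remaining $n$, then for every prime $p'\in J_2/m$ the integer $p'm$ lies in $\cM(N_1e^{\beta})$ and has largest prime factor $p'$. By the prime number theorem with its classical error term, $J_1/m$ and $J_2/m$ contain asymptotically the same number of primes. This proves \eqref{move}.

Apply \eqref{move} with $N_1=N$, and again with $N_1=Ne^{-\beta}$ and the two intervals interchanged. Then average over intervals $J_2$ which tile $J$, up to a remainder of length $O(X/T_0)$. Up to an error $o(1/G)$, the density of $\cM$ in $J_1$ lies between the densities of $\cM(Ne^{-\beta})$ and $\cM(Ne^{\beta})$ in $J$, and so does $1/g$. An element of $J$ which lies in the second set but not the first has a divisor in $(Ne^{-\beta},Ne^{\beta}]$, and hence one in $(x_0e^{-2\beta}/N,x_0e^{2\beta}/N]$. By Lemma \ref{fordlem}, the two densities differ by $O(\beta^{1/2}/G)=o(1/G)$.
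\end{proof}

\section{Independence of small prime factors}\label{sec-sieve}

\subsection{Sieve majorants}
The only sieve we need is the following form of Brun's pure sieve. For a family of events $(E_i)$ we write $E_S=\bigcap_{i\in S}E_i$.

\begin{lemma}\label{brun}
Let $(E_i)$ and $(E_i')$ be two families of events with the same finite index set, and let $R\in\mathbb{N}$. The distance between the laws of the random sets $\{i:E_i\text{ occurs}\}$ and $\{i:E'_i\text{ occurs}\}$ is
\[ \ll2^R\sum_{|S|\le R}|\Prob(E_S)-\Prob(E'_S)|+2^R\sum_{|S|=R}\Prob(E'_S). \]
\end{lemma}

\begin{proof}
Let $|S_0|<R$. By the Bonferroni inequalities, the probability that the first random set equals $S_0$ is $\sum_{S\supset S_0,\,|S|<R}(-1)^{|S\setminus S_0|}\Prob(E_S)$, with an error of at most $\sum_{S\supset S_0,\,|S|=R}\Prob(E_S)$. The probability that it has size at least $R$ is at most $\sum_{|S|=R}\Prob(E_S)$. The same holds for the second set. Now subtract and sum over $S_0$.
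\end{proof}

For $B\in\{B_0,B_1\}$, let $\omega_B(n)$ be the number of distinct prime factors of $n$ in $(e^B,X^{1/B}]$. The sum of $1/p$ over this range is
\[ \mu_B=\ell-2\log B+o(1). \]
Our two majorants for $\cM$ are the sets
\[ \cU_i:=\{n:\omega_{B_i}(n)\ge\alpha\ell-10\log B_i\}\qquad(i=0,1). \]

\begin{lemma}\label{indep}
There are $\theta_0\le\ell^8/G$ and $\theta_1\le t^{16}/G$ with the following property. Let $i\in\{0,1\}$, $B=B_i$ and $k\le B/(100\ell)$, and let $h_1,\dots,h_k$ be distinct integers in $[0,X]$. Let $\mathbf{n}$ be uniform on an arithmetic progression of at least $X^{1/2}$ positive integers, whose common difference has no prime factor above $e^B$. Then the joint law of the events $\mathbf{n}+h_j\in\cU_i$ is within $O(e^{-B/20})$ of that of $k$ independent events of probability $\theta_i$.
\end{lemma}

\begin{proof}
Consider the events $p\mid\mathbf{n}+h_j$ with $e^B<p\le X^{1/B}$. At most $k^2L$ of these primes divide a difference $h_j-h_{j'}$ with $j\ne j'$, and we may ignore them at a cost of $O(k^3Le^{-B})$. For the others, compare with the model in which $\mathbf{n}$ is uniform modulo the product of the primes. We use Lemma \ref{brun} with $R=\lceil B/10\rceil$. The first sum there has at most $X^{1/5}$ terms, each at most $X^{-1/2}$. The second sum contributes at most $(2k\ell)^R/R!\le(e/5)^R\le e^{-B/20}$.

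This model is within $O(k^2e^{-B})$ of the one in which all the events $p\mid\mathbf{n}+h_j$ are independent, with probabilities $1/p$. Let $\theta_i$ be the probability of $\cU_i$ in the latter model. By Markov's inequality applied to $\alpha^{\omega_B}$,
\begin{equation}\label{rankin}
\theta_i\le\alpha^{-\alpha\ell+10\log B}e^{(\alpha-1)\mu_B}\le B^3L^{-\delta},
\end{equation}
which gives the stated bounds.
\end{proof}

Say that $n$ and $n'$ are \emph{linked} if some block in $\cR_1$ contains a prime factor of each.

\begin{corollary}\label{crude}
\begin{enumerate}
\item If $E\subset\cU_0\cap J$, then $\|A_E\|^2\ll\ell^{12}(G|E|/X)^{1/2}$.
\item If $1\le H\le X$, the number of linked pairs $n,n'\in\cU_0\cap J$ with $0<|n-n'|\le H$ is $\ll\ell^{-100}HX/G^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
A window meeting $J$ contains $O(G)$ integers, so Lemma \ref{indep} with $k\le3$ gives $\|A_{\cU_0\cap J}\|_3\ll\ell^8$. Part (1) follows, since $\|A_E\|^2\le\|A_E\|_1^{1/2}\|A_E\|_3^{3/2}$.

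For (2), fix $h=n'-n>0$ and primes $p,p'$ in the same block. If $p\ne p'$, then by Lemma \ref{indep} there are $\ll\ell^{16}X/(G^2pp')$ pairs with $p\mid n$ and $p'\mid n'$. If $p=p'$ the bound is $p$ times larger, but then $p\mid h$. Now sum over $h\le H$ and use \eqref{blocksum}.
\end{proof}

\subsection{The determinant equation}
To show that entries with few prime factors are rare, even in pairs, we need a standard consequence of Weil's bound. Let $I$ be the set of integers in $[\eps N,N]$, and let $\cT_h$ be the set of integer solutions of $cd=ab+h$ with $a,b,c\in I$. Write $\sigma_{-1}(h)=\sum_{k\mid h}1/k$.

\begin{lemma}\label{det}
Let $1\le h\le L$. Then $|\cT_h|\asymp\sigma_{-1}(h)X$. If $q\le X^{1/100}$ is squarefree and coprime to $h$, then the reduction modulo $q$ of a uniform element of $\cT_h$ is within $O(X^{-1/10})$ of a uniform solution of $cd\equiv ab+h\pmod q$.
\end{lemma}

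\begin{proof}
Fix a solution $(a_0,b_0,c_0,d_0)$ modulo $q$, and fix $c\in I$ with $c\equiv c_0$. Put $r=cq$ and $w=cd_0-h$. We must count the $(a,b)\in I^2$ whose reduction modulo $r$ lies in
\[ S:=\{(a,b): ab\equiv w \ (\mathrm{mod}\ r),\ (a,b)\equiv(a_0,b_0)\ (\mathrm{mod}\ q)\}. \]
Splitting according to $k=(a,r)$ gives
\[ \sum_{ab\equiv w\,(r)}e\Big(\frac{xa+yb}{r}\Big)=\sum_{k\mid(w,y,r)}k\,\mathrm{Kl}(x,yw/k^2;r/k), \]
where $\mathrm{Kl}$ is the Kloosterman sum. By Weil's bound \cite[Corollary 11.12]{IK}, this has absolute value at most $r^{1/2+o(1)}(w,r)(x,y,r)^{1/2}$. We have $(w,r)\le hq$. Detecting the congruences modulo $q$ by additive characters shifts $x$ and $y$ by multiples of $c$. Hence the same exponential sum taken over $S$ is at most $q^2N^{1/2+o(1)}(x,y,c)^{1/2}$. By completion of sums, our count is therefore $|I|^2|S|/r^2+O(q^2N^{1/2+o(1)})$.

We compute $|S|$ by the Chinese remainder theorem. Let $p\mid r$ and $p^j\,\|\,c$, with $j\ge0$. If $p\mid q$ there are $p^j$ local solutions, because $a_0$ is a unit modulo $p$ when $j\ge1$. If $p\nmid q$ there are $p^j\sum_{k\mid p^j}\mathfrak{c}_k(h)/k$, where $\mathfrak{c}_k$ is the Ramanujan sum. Thus
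\[ \frac{|S|}{r^2}=\frac1{cq^2}\sum_{k\mid c,\ (k,q)=1}\frac{\mathfrak{c}_k(h)}k. \]
Now sum over $c$, using $|\mathfrak{c}_k(h)|\le h$. The number of elements of $\cT_h$ in our residue class is
\[ \frac{|I|^2\log(1/\eps)}{q^3}\sum_{(k,q)=1}\frac{\mathfrak{c}_k(h)}{k^2}+O(q^2N^{3/2+o(1)}). \]
The main term does not depend on the class, and there are at most $q^4$ classes. When $q=1$ the series equals $\sigma_{-1}(h)/\zeta(2)$. Both statements follow.
\end{proof}

\section{Two lemmas on matrices}\label{sec-linear}

In this section $\|\cdot\|$ is the Euclidean norm or the operator norm. The first lemma is a crude version of estimates in \cite{RV,Tro1}.

\begin{lemma}\label{submatrix}
Let $q\in\mathbb{N}$, and let $M$ be a real matrix with at most $e^q$ rows and at most $e^q$ columns. Form $\mathbf{M}$ by keeping each row and each column independently with probability $\theta$. Suppose that $\Lambda$ is an upper bound for $\theta^2\|M\|^2$, for $\theta$ times the squared norm of each row and column, and for the square of each entry. Then $\E\tr(\mathbf{M}^*\mathbf{M})^q\le(Cq^2\Lambda)^q$, where $C$ is absolute.
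\end{lemma}

\begin{proof}
Let $Z_i$ be positive semidefinite matrices of dimension at most $e^q$ and norm at most $b$. Let $\boldsymbol\xi_i$ be independent Bernoulli variables of mean $\theta$, and put $m=\theta\|\sum Z_i\|$. The matrix Chernoff bound \cite[Theorem 1.1]{Tro2} gives $\Prob(\|\sum\boldsymbol\xi_iZ_i\|\ge x)\le e^q(em/x)^{x/b}$ for $x\ge m$. Hence
\begin{equation}\label{chernoff}
\Big(\E\big\|\sum\boldsymbol\xi_iZ_i\big\|^q\Big)^{1/q}\ll\theta\big\|\sum Z_i\big\|+qb.
\end{equation}

Select the columns first, obtaining a matrix $\mathbf{M}_1$ with rows $\mathbf{r}_j$. Applying \eqref{chernoff} to the matrices $\mathbf{r}_j^*\mathbf{r}_j$, we see that the conditional $L^q$ norm of $\|\mathbf{M}\|^2$ is
\[ \ll\theta\|\mathbf{M}_1\|^2+q\max_j\|\mathbf{r}_j\|^2. \]
By \eqref{chernoff} with $Z_i=c_ic_i^*$, where the $c_i$ are the columns of $M$, the first term has $L^q$ norm $O(q\Lambda)$. By \eqref{chernoff} with $Z_i$ the diagonal matrix whose entries are the squares of those of $c_i$, the second has $L^q$ norm $O(q^2\Lambda)$. Finally, the trace is at most $e^q\|\mathbf{M}\|^{2q}$.
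\end{proof}

The second lemma records some familiar properties of the Johnson scheme. Let $\cP\subset\cR_1$ be a block. Let $D_j$ map functions on $j$-subsets of $\cP$ to functions on $(j-1)$-subsets by the rule $D_jf(S)=\sum_{p\notin S}f(S\cup\{p\})$. Let $\Pi_{\cP}$ be the orthogonal projection onto $\ker D_t$.

\begin{lemma}\label{johnson}
We have $\|\Pi_{\cP}D_{t+1}\|^2\le|\cP|$ and $\|(1-\Pi_{\cP})f\|^2\le\frac2{|\cP|}\|D_tf\|^2$. Every entry of $\Pi_{\cP}D_{t+1}$ has absolute value at most $2$.
\end{lemma}

\begin{proof}
Comparing entries gives $D_{j+1}D_{j+1}^*=D_j^*D_j+|\cP|-2j$. The case $j=t$ shows that $\|D_{t+1}^*f\|^2\le|\cP|\|f\|^2$ on $\ker D_t$, which is the first statement. The case $j=t-1$ shows that the squares of the nonzero singular values of $D_t$ are at least $|\cP|/2$, which is the second.

In particular, each row of $1-\Pi_{\cP}$ has squared norm at most $2t/|\cP|$. Each column of $D_{t+1}$ has squared norm $t+1$. By \eqref{blocksize} the entries of $(1-\Pi_{\cP})D_{t+1}$ are at most $1$ in absolute value, and the last statement follows.
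\end{proof}

\part{The pair correlation}

\section{Passing to good entries}\label{sec-good}

\begin{definition}
An integer is \emph{regular} if it has at least $K$ prime factors in $\cR_1$ and at least one in each of $\cR_2$ and $\cR_3$, and no block in these ranges contains two of its prime factors, counted with multiplicity. Its \emph{marks} are its $K$ least prime factors in $\cR_1$ together with its least prime factor in each of $\cR_2$ and $\cR_3$. Its \emph{family} is the set of integers obtained by replacing each mark with any prime from the same block.
\end{definition}

The families partition the regular integers. Let $\cM^{\sharp}$ be the union of the families which are contained in $\cM\cap J\cap\cU_0\cap\cU_1$. By Corollary \ref{crude}(1) and \eqref{ford},
\begin{equation}\label{l2crude}
\|A_E\|\ll\ell^6\qquad\text{for all }E\subset\cM^{\sharp}.
\end{equation}

\begin{proposition}\label{good}
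Let $\cM^{\flat}=(\cM\cap J)\setminus\cM^{\sharp}$. Then $\|A_{\cM^{\flat}}\|^2\ll\ell^{-1/6}$.
\end{proposition}

\begin{proof}
Within a family, $\log n$ varies by at most $\eta':=(K+2)\eta$, and $\omega_B(n)$ varies by at most $2$. Hence each $n\in\cM^{\flat}$ satisfies one of the following:
\begin{enumerate}
\item $\omega_B(n)<\alpha\ell-10\log B+2$ for some $B\in\{B_0,B_1\}$;
\item $n$ has fewer than $K$ distinct prime factors in $\cR_1$;
\item $n\in\cU_0$, and $n$ has no prime factor in $\cR_2$, or none in $\cR_3$, or two in one block;
\item $n\in\cU_0$, and $n$ is within $O(\eta X)$ of an endpoint of $J$ or has a divisor in $(Ne^{-\eta'},N]$.
\end{enumerate}
By the triangle inequality we may treat the corresponding sets $E$ separately.

\emph{Cases \textup{(3)} and \textup{(4)}.} If $f$ is multiplicative and $0\le f(p^j)\le2$, then $\sum_{n\le x}f(n)\ll x\exp\big(\sum_{p\le x}(f(p)-1)/p\big)$ \cite[Theorem 01]{HT}. We apply this to $\alpha^{\omega_{B_0}}$, and to its restriction to integers with no prime factor in $\cR_i$. As in \eqref{rankin}, the number of $n\in\cU_0\cap J$ divisible by $pp'$ is $\ll\ell^8X/(Gpp')$ for $p,p'\le X^{1/10}$. The number with no prime factor in $\cR_i$ is $\ll\ell^8(X/G)\exp(-\sum_{p\in\cR_i}1/p)$. By \eqref{blocksum} and Mertens' theorem, case (3) contains $O(\ell^{-90}X/G)$ integers. So does case (4), by Lemma \ref{fordlem}. Corollary \ref{crude}(1) now disposes of both cases.

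\emph{Models for cases \textup{(1)} and \textup{(2)}.} Let $1\le h\le 2X/T$. We choose a random integer $\mathbf{n}$, or a random pair $(\mathbf{n},\mathbf{n}+h)$, in one of two ways, indexed by $w\in\{1,2\}$. If $w=1$, then $\mathbf{n}$ is uniform on $[1,X]$. If $w=2$, then $\mathbf{n}=\mathbf{a}\mathbf{b}$, where $(\mathbf{a},\mathbf{b})$ is uniform on $I^2$ for a single integer and $(\mathbf{a},\mathbf{b},\mathbf{c},\mathbf{d})$ is uniform on $\cT_h$ for a pair. Every entry in $J$ is a product of two elements of $I$. Hence, for $E\subset\cM\cap J$ and either value of $w$,
\[ |E|\ll X\,\Prob(\mathbf{n}\in E),\qquad\#\{n:n,n+h\in E\}\ll\sigma_{-1}(h)X\,\Prob(\mathbf{n},\mathbf{n}+h\in E). \]
The function $\sigma_{-1}$ has bounded mean. So by \eqref{kernel} it suffices to prove, for one value of $w$, that
\begin{equation}\label{goal}
\Prob(\mathbf{n}\in E)\ll\ell^{-1/6}G^{-1},\qquad\Prob(\mathbf{n},\mathbf{n}+h\in E)\ll\ell^{-1/3}G^{-2}.
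\end{equation}

Call the primes in $(e^{B_0},X^{1/B_0}]$ \emph{large}. Consider divisibility by the large primes and by the primes of $\cR_1$, omitting those which divide $h$. The omitted primes all lie in $\cR_1$, and their reciprocals sum to $o(1)$. Apply Lemma \ref{brun} with $R=\lfloor\ell^2/100\rfloor$, using Lemma \ref{det} for pairs with $w=2$ and trivial counting otherwise. At a cost of $O(L^{-10})$, we may assume that different primes behave independently, that $p$ divides each of our integers with probability $w/p+O(1/p^2)$, and that it never divides both. At a further cost of $O(e^{-B_0})$, we may assume that the large prime factors of $\mathbf{n}$ and $\mathbf{n}+h$ are independent of each other.

\emph{Case \textup{(1)}.} Take $w=2$. By Markov's inequality applied to $(\alpha/2)^{\omega_B}$, the probability for a single integer is
\[ \ll(2/\alpha)^{\alpha\ell-10\log B}e^{(\alpha-2)\mu_B}\ll L^{-\delta}B^{-2}\ll\ell^{-2}G^{-1}. \]
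For a pair we get the square of this, and \eqref{goal} follows.

\emph{Case \textup{(2)}.} There is much less room here. Put $\mu=\mu_{B_0}=\ell-4\log\ell+o(1)$ and $v=\lfloor\alpha(\mu+\log\ell)\rfloor$. We split $E$ into two parts, using $w=1$ where $\omega_{B_0}>v$ and $w=2$ where $\omega_{B_0}\le v$.

We have $\sum_{p\in\cR_1}1/p=(1+o(1))\log\ell$. So the condition on $\cR_1$ has probability at most $\ell^{-w+o(1)}$ for a single integer. For a pair it forces fewer than $2K$ of these primes to occur in total, which has probability at most $\ell^{-2w+o(1)}$.

Next, $\Prob(\omega_{B_0}=j)\ll e^{-w\mu}(w\mu+1)^j/j!$. Since $v/\mu\to\alpha\in(1,2)$, in both parts the condition on $\omega_{B_0}$ has probability $\ll e^{-w\mu}(w\mu)^v/v!$. Now $2^v\asymp\ell e^{\mu}$. So by Stirling's formula and \eqref{convex}, in both parts the probability for a single integer is at most
\[ \ell^{-1+o(1)}e^{-\mu}\frac{\mu^v}{v!}\le\ell^{-3/2+o(1)}e^{-\mu Q(v/\mu)}\le\ell^{4\delta-\alpha\log\alpha+o(1)}G^{-1}. \]
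For a pair we again get the square. Since $\alpha\log\alpha-4\delta=0.184\ldots>\frac16$, this proves \eqref{goal}.
\end{proof}

\section{An estimate for Dirichlet polynomials}\label{sec-dirichlet}

The next result says that one further average over a block removes all the fine structure of $A_E$. Its proof follows the method of Matom\"aki and Radziwi\l\l{} \cite{MR}.

\begin{proposition}\label{mr}
Let $E\subset\cM^{\sharp}$ be a union of families, and let $\cP\subset\cR_1$ be a block. Then
\[ \Big\|\frac1{|\cP|}\sum_{p\in\cP}(A_E-\ol{A_E})(\,\cdot-\log p)\Big\|\ll t^{-9}. \]
\end{proposition}

We use three standard bounds \cite[Theorems 9.1, 9.4 and 9.6]{IK}. Let $f(\tau)=\sum_{n\le Y}a_nn^{-i\tau}$ with $\sum|a_n|^2=1$, and let $\mathcal{Z}\subset[-V,V]$ be $1$-separated. Then
\begin{gather}
\int_{-V}^V|f|^2\ll V+Y,\qquad\sum_{\tau\in\mathcal{Z}}|f(\tau)|^2\ll(V+Y)\log2Y,\label{mvt}\\
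\sum_{\tau\in\mathcal{Z}}|f(\tau)|^2\ll(Y+|\mathcal{Z}|V^{1/2})\log2V.\label{hm}
\end{gather}
For a finite set $F\subset\mathbb{N}$ we write $\widehat F(\tau)=\sum_{n\in F}n^{-i\tau}$. By the Vinogradov--Korobov zero-free region, every block $\cP_3\subset\cR_3$ satisfies
\begin{equation}\label{vk}
\widehat{\cP_3}(\tau)\ll L^{-10}\min\cP_3\qquad(L^{10}\le|\tau|\le XL).
\end{equation}

\begin{proof}[Proof of Proposition \ref{mr}]
We use Plancherel's theorem. The Fourier transform of $A_E-\ol{A_E}$ is
\[ \ll|\widehat E(\tau)|\min(1/T,1/|\tau|)\min(1,|\tau|/T_0), \]
and the average over $p$ multiplies it by $\widehat{\cP}(\tau)/|\cP|$. By \eqref{l2crude}, the $\tau$ with $|\widehat{\cP}(\tau)|\le t^{-10}|\cP|$ contribute $O(t^{-20}\ell^{12})$ to the squared norm. Those with $|\tau|\le L^{10}$ contribute $O(G^2L^{-10})$ trivially. Those with $|\tau|\ge XL$ contribute $O(1/L)$, by \eqref{mvt} on dyadic ranges. Let $\Omega$ be the set of the remaining $\tau$. It suffices to show that $\int_{\Omega}|\widehat E|^2\ll X^2L^{-2}$.

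Split $E$ according to the block $\cP_2$ which contains the mark in $\cR_2$. There are fewer than $L$ pieces. So we may assume that $\cP_2$ is the same throughout $E$, provided that we prove
\begin{equation}\label{omegagoal}
\int_{\Omega}|\widehat E|^2\ll X^2L^{-4}.
\end{equation}
Let $P$ and $P_2$ be the least elements of $\cP$ and $\cP_2$. Since $E$ is a union of families, we have $\widehat E=\widehat{\cP_2}\widehat F$ with $F\subset[1,X/P_2]$.

\emph{Case 1: $|\widehat{\cP_2}(\tau)|\le P_2^{9/10}$.} Let $j=\lceil\log P_2/\log P\rceil\le\ell^{100}$. The polynomial $\widehat{\cP}^j\widehat F$ has length at most $2^jPX$. Its coefficients sum to at most $|\cP|^jX/P_2$. Each is at most $(j+1)!$, because an element of $F$ has at most one prime factor in $\cP$. On $\Omega$ we have $|t^{10}\widehat{\cP}|>|\cP|$. So by \eqref{mvt} this case contributes
\[ \le P_2^{9/5}\Big(\frac{t^{10}}{|\cP|}\Big)^{2j}\int_{-XL}^{XL}|\widehat{\cP}^j\widehat F|^2\ll PLX^2P_2^{4/5}\Big(\frac{2(j+1)t^{20}}{|\cP|}\Big)^j. \]
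By \eqref{blocksize}, the last bracket is at most $t^{22}/P\le P^{-0.97}$. Since $P\le L$, $P^j\ge P_2$ and $P_2\ge e^{\ell^2}$, the contribution is $\ll X^2e^{-\ell^2/10}$.

\emph{Case 2: $|\widehat{\cP_2}(\tau)|>P_2^{9/10}$.} This case contributes $\ll\sum_{\tau\in\mathcal{Z}}|\widehat E(\tau)|^2$ for some $1$-separated set $\mathcal{Z}\subset\Omega$ of such $\tau$. Apply \eqref{mvt} to the $j$th power of $\widehat{\cP_2}$, where now $j=\lceil L/\log P_2\rceil\ll L/\ell^2$. This gives
\[ |\mathcal{Z}|\ll L^2(2j)^jP_2^{j/5}=X^{1/5+o(1)}. \]
Split $E$ again, according to the block $\cP_3$ which contains the mark in $\cR_3$. Then $\widehat E$ is a sum of at most $L^2$ products $\widehat{\cP_3}\widehat{F_3}$, where $F_3\subset[1,X/P_3]$ and $P_3=\min\cP_3\le X^{1/10}$. By \eqref{hm} we have $\sum_{\tau\in\mathcal{Z}}|\widehat{F_3}(\tau)|^2\ll L(X/P_3)^2$. By \eqref{vk}, the contribution is $\ll X^2L^{4+1-20}$. This proves \eqref{omegagoal}.
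\end{proof}

\section{Decoupling two types}\label{sec-decouple}

The \emph{type} of a regular integer is the set of $K$ blocks which contain its marks in $\cR_1$. For disjoint types $\sigma,\sigma'$, let $E_{\sigma,\sigma'}$ be the set of $n\in\cM^{\sharp}$ which have type $\sigma$ and have no prime factor in a block of $\sigma'$. This is a union of families. The following is the main step of the proof.

\begin{proposition}\label{decouple}
Let $E=E_{\sigma,\sigma'}$ and $E'=E_{\sigma',\sigma}$. Then $\langle A_E,A_{E'}\rangle=\langle\ol{A_E},A_{E'}\rangle+O(t^{-8})$.
\end{proposition}

\subsection{Lifting}
Let $W$ be the product of all the primes in the $2K$ blocks of $\sigma\cup\sigma'$, so that $W=X^{o(1)}$. Let $\cS$ be the set of products of one prime from each block of $\sigma$, and let $s_0=\min\cS$. Then $E=\{sm:s\in\cS,\ m\in F\}$, where the elements of $F$ are coprime to $W$ and
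\begin{equation}\label{Fprops}
F\subset\cU_0\cap\cU_1\cap[\eps X/s_0,X/s_0],\qquad|\cS|\le s_0\le G.
\end{equation}

Let $\cD$ be the set of divisors of $W$ with exactly $t$ prime factors in each of the $2K$ blocks. Let $\cV$ be the set of divisors of $W$ with $t+1$ prime factors in each block of $\sigma$ and $t$ in each block of $\sigma'$. Then
\begin{equation}\label{Vsize}
|\cV|\le t^{-K}|\cS||\cD|.
\end{equation}
Define $U:\R^{\cV}\to\R^{\cD}$ by $Uf(d)=\sum_{v\in\cV,\,d\mid v}f(v)$. Define $\cS',s_0',F',\cV',U'$ in the same way, with $\sigma$ and $\sigma'$ interchanged.

Identifying a divisor of $W$ with a subset of each block, we let $\Pi=\bigotimes_{\cP\in\sigma\cup\sigma'}\Pi_{\cP}$ act on $\R^{\cD}$. The operator $U$ is the tensor product of $D_{t+1}$ on the blocks of $\sigma$ and the identity on those of $\sigma'$. Lemma \ref{johnson} therefore gives
\begin{equation}\label{norms}
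\|\Pi U\|^2\le|\cS|,\qquad\|\Pi U'\|^2\le|\cS'|,
\end{equation}
and shows that the entries of $M:=U'^*\Pi U$ are at most $4^K$ in absolute value. Each column of $U$ or $U'$ has squared norm $(t+1)^K$.

On functions of $(y,d)\in\R\times\cD$ we use the norm given by $\|f\|^2=|\cD|^{-1}\int\sum_d|f(y,d)|^2\,\mathrm{d}y$, and we let our operators act for each $y$ separately. For a function $f$ on $\R$, write
\[ f^{\cD}(y,d)=f(y-\log d),\qquad f^{\cV}(y,v)=f(y-\log v). \]
The map $f\mapsto f^{\cD}$ is an isometry. Hence
\begin{equation}\label{split}
\langle A_E-\ol{A_E},A_{E'}\rangle=\big\langle(1-\Pi)(A_E-\ol{A_E})^{\cD},A_{E'}^{\cD}\big\rangle-\big\langle\Pi\ol{A_E}^{\cD},A_{E'}^{\cD}\big\rangle+\big\langle\Pi A_E^{\cD},A_{E'}^{\cD}\big\rangle.
\end{equation}
We will bound each term by $O(t^{-8})$.

First note that $A_E(u)=\sum_{s\in\cS}A_F(u-\log s)$. It follows that
\[ (A_E^{\cD}-UA_F^{\cV})(y,d)=A_{E_d}(y-\log d),\qquad E_d:=\{sm:s\in\cS,\ (s,d)>1,\ m\in F\}. \]
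By \eqref{blocksize} we have $|E_d|\ll t^{-998}|E|$. So Corollary \ref{crude}(1) gives
\begin{equation}\label{lift}
\|A_E^{\cD}-UA_F^{\cV}\|\ll t^{-100},\qquad\|\ol{A_E}^{\cD}-U\ol{A_F}^{\cV}\|\ll t^{-100},
\end{equation}
and similarly for $E'$.

\subsection{The first two terms}
Put $f=A_E-\ol{A_E}$ and let $\cP\in\sigma\cup\sigma'$. Let $d_1$ run over the integers obtained by removing one prime of $\cP$ from an element of $\cD$. There are $\ll t|\cD|/|\cP|$ of these. By Lemma \ref{johnson},
\[ \|(1-\Pi_{\cP})f^{\cD}\|^2\le\frac2{|\cP||\cD|}\sum_{d_1}\Big\|\sum_{p\in\cP,\ p\nmid d_1}f(\,\cdot-\log p)\Big\|^2\ll t\Big(t^{-9}+\frac{t\|f\|}{|\cP|}\Big)^2\ll t^{-17}, \]
where we used Proposition \ref{mr}, \eqref{blocksize} and \eqref{l2crude}. The $\Pi_{\cP}$ are commuting projections, so $\|(1-\Pi)f^{\cD}\|\ll t^{-17/2}$. By \eqref{l2crude}, the first term of \eqref{split} is $O(t^{-8})$.

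For the second term, note that $\ol{A_F}$ is supported on an interval of length $O(1)$. It is bounded by $T_0/T$ times the number of elements of $\cU_0$ in an interval of length $\asymp X/(s_0T_0)$. By Lemma \ref{indep} with $k=1$, this is $\ll\ell^8/s_0$. So by \eqref{Fprops}, \eqref{Vsize} and \eqref{norms},
\[ \|\Pi U\ol{A_F}^{\cV}\|^2\le\frac{|\cS||\cV|}{|\cD|}\|\ol{A_F}\|^2\ll t^{-K}\ell^{16}. \]
Together with \eqref{lift} and \eqref{l2crude}, this bounds the second term.

\subsection{The third term}
By \eqref{lift} and \eqref{l2crude}, it is enough to bound
\begin{equation}\label{third}
\frac1{|\cD|}\int_{\R}|\Sigma(y)|\,\mathrm{d}y,\qquad\Sigma(y):=\sum_{v\in\cV,\ v'\in\cV'}M(v',v)A_F(y-\log v)A_{F'}(y-\log v').
\end{equation}
Let $\mathcal{N}_y$ be the set of integers $n=vm$ with $v\in\cV$, $m\in F$ and $y<\log n\le y+1/T$. Define $\mathcal{N}'_y$ similarly. Such an $n$ lies in $\cU_1$, and it determines $v=(n,W)$. Therefore
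\[ \Sigma(y)=\sum_{n\in\mathcal{N}_y,\ n'\in\mathcal{N}'_y}M\big((n',W),(n,W)\big). \]
We will compare the matrix of this bilinear form with a random submatrix.

Put $q=t^2$ and $n_0=\lfloor e^y\rfloor$, and let $Z$ be the power of two with $Z<n_0\le2Z$. The elements of $\cV$ and $\cV'$ are $e^{O(t\ell)}$. So only $O(q)$ values of $Z$ matter, and they satisfy $Z\gg X$ and $4Z/T\le e^q$.

Define a matrix $M_{n_0}$ as follows. Its columns are indexed by the $n\in(n_0,n_0+4Z/T]$ with $(n,W)\in\cV$ and $(n,W)\ge Zs_0/X$. Its rows are indexed by the $n'$ in the same interval with $(n',W)\in\cV'$ and $(n',W)\ge Zs_0'/X$. Its entries are $M((n',W),(n,W))$. It has the following three properties.
\begin{enumerate}
\item By \eqref{Fprops}, the column and row indices include $\mathcal{N}_y$ and $\mathcal{N}_y'$ respectively. No integer indexes both a row and a column, since $\cV\cap\cV'=\emptyset$.
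\item For fixed $Z$, and with the indices translated by $-n_0$, the matrix depends only on $n_0$ modulo $W$.
\item Each $v\in\cV$ arises from $\ll X/(Ts_0)+1\ll G/|\cS|$ columns, and each $v'\in\cV'$ from $\ll G/|\cS'|$ rows. Since $M=(\Pi U')^*(\Pi U)$, it follows from \eqref{norms} that $\|M_{n_0}\|\ll G$, and that each row and column has squared norm $\ll Gt^K$.
\end{enumerate}
Let $M_{n_0}^{\cU}$ be the submatrix on the indices which lie in $\cU_1$.

Now let $\mathbf{n}_0$ be uniform on the integers of $(Z,2Z]$ in a fixed residue class modulo $W$. By (2), the trace of $((M^{\cU}_{\mathbf{n}_0})^*M^{\cU}_{\mathbf{n}_0})^q$ is a fixed polynomial in the indicators of the events $\mathbf{n}_0+h\in\cU_1$, where $1\le h\le4Z/T$. It has degree at most $2q$, and the absolute values of its coefficients sum to at most $e^{2q^2}4^{2Kq}\le e^{3t^4}$. Since $B_1=t^5$, Lemma \ref{indep} shows that its expectation changes by $o(1)$ if these events are replaced by independent events of probability $\theta_1$.

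After this replacement, (1) and (3) allow us to apply Lemma \ref{submatrix} with $\Lambda\ll t^{K+32}$. Hence
\[ \E\|M_{\mathbf{n}_0}^{\cU}\|^{2q}\le\big(O(t^{K+36})\big)^q. \]
By Markov's inequality, $\|M_{\mathbf{n}_0}^{\cU}\|\le t^{K/2+20}$ with probability at least $1-e^{-10q}$. This holds for every residue class and every relevant $Z$. Since each $n_0$ arises from a set of $y$ of measure at most $1/n_0$, we conclude that
\[ |\Sigma(y)|\le t^{K/2+20}|\mathcal{N}_y|^{1/2}|\mathcal{N}'_y|^{1/2} \]
for all $y$ outside a set of measure $O(qe^{-10q})$. On that set the trivial bound $|\Sigma(y)|\le4^Ke^{2q}$ is enough. Finally, by \eqref{Vsize},
\[ \frac1{|\cD|}\int|\mathcal{N}_y|\,\mathrm{d}y=\frac{|\cV||F|}{|\cD|T}\le t^{-K}\frac{|E|}T\ll t^{-K}, \]
and the same bound holds for $\mathcal{N}_y'$. By Cauchy--Schwarz, \eqref{third} is $\ll t^{20-K/2}=t^{-30}$. This completes the proof of Proposition \ref{decouple}.\qed

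\section{Putting everything together}\label{sec-final}

\begin{proof}[Proof of Theorem \ref{main}]
Write $A=A_{\cM\cap J}$ and $A^{\sharp}=A_{\cM^{\sharp}}$. The sets $E_{\sigma,\sigma'}\times E_{\sigma',\sigma}$ are disjoint and contain no pair $(n,n)$. Together they contain every pair in $(\cM^{\sharp})^2$ which is not linked. So by \eqref{kernel} and Corollary \ref{crude}(2) with $H=2X/T$,
\[ \|A^{\sharp}\|^2=\frac{|\cM^{\sharp}|}T+\sum_{\sigma,\sigma'}\langle A_{E_{\sigma,\sigma'}},A_{E_{\sigma',\sigma}}\rangle+O(\ell^{-100}). \]
Similarly, $\langle\ol{A^{\sharp}},A^{\sharp}\rangle$ counts pairs $(n,n')$ with a weight in $[0,T_0/T^2]$ which vanishes unless $|n-n'|\le X/T_0$. This time the pairs $(n,n)$ are negligible, and Corollary \ref{crude}(2) with $H=X/T_0$ gives
\[ \langle\ol{A^{\sharp}},A^{\sharp}\rangle=\sum_{\sigma,\sigma'}\langle\ol{A_{E_{\sigma,\sigma'}}},A_{E_{\sigma',\sigma}}\rangle+O(\ell^{-100}). \]
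There are at most $(\ell/\eta)^{2K}\le t$ pairs of types. So Proposition \ref{decouple} gives
\begin{equation}\label{sharp}
\|A^{\sharp}\|^2=|\cM^{\sharp}|/T+\langle\ol{A^{\sharp}},A^{\sharp}\rangle+O(\ell^{-100}).
\end{equation}

Put $\kappa=\|A\|_1=|\cM\cap J|/T$, and note that $\kappa\asymp|J|/X\gg\ell^{-1/10}$. By \eqref{kernel} and Proposition \ref{good},
\begin{equation}\label{flat}
\|A-A^{\sharp}\|_1\le\|A-A^{\sharp}\|^2=o(\kappa).
\end{equation}
By Lemma \ref{regular} and the definition of $T$, we have $\ol A(u)\le\lambda+o(1)$ for all $u$. Equality holds when $e^u\in J$, unless $e^u$ is within $O(X/T_0)$ of an endpoint. Thus $\langle\ol A,A\rangle=(\lambda+o(1))\kappa$. Also
\[ 0\le\langle\ol A,A\rangle-\langle\ol{A^{\sharp}},A^{\sharp}\rangle\le2\|\ol A\|_{\infty}\|A-A^{\sharp}\|_1=o(\kappa). \]
Combining these facts with \eqref{sharp} and \eqref{flat}, we obtain $\|A\|^2=(1+\lambda+o(1))\kappa$.

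For $n,n'\in J$ we have $T|\log(n/n')|=(1+o(1))|n-n'|/(\lambda g)$. What we have just proved holds for every fixed $\lambda$. So by \eqref{kernel} and monotonicity in $\lambda$,
\begin{equation}\label{fejer}
\sum_{n,n'\in\cM\cap J}\Big(1-\frac{|n-n'|}{\lambda g}\Big)^+=(1+\lambda+o(1))|\cM\cap J|.
\end{equation}
Equivalently, the convex functions
\[ \Phi_N(\lambda):=\frac{1}{|\cM\cap J|}\sum_{\substack{n,n'\in\cM\cap J\\ n<n'}}\Big(\lambda-\frac{n'-n}{g}\Big)^+ \]
tend pointwise to $\lambda^2/2$. Hence their right derivatives tend to $\lambda$, which is the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{variance}]
Up to an error $O(G^3)$ from the endpoints, the integral over $J$ of $|\cM\cap(x,x+\lambda g]|$ is $\lambda|J|$. With the same error, the integral of its square is $\lambda g$ times the left side of \eqref{fejer}, which is $(\lambda+\lambda^2+o(1))|J|$.
\end{proof}

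\begin{proof}[Proof of Corollary \ref{short}]
Suppose first that $J$ is admissible and $H=o(|J|)$. Fix a large $\lambda$. The interval $(x,x+H]$ lies between unions of $k$ and of $k+1$ consecutive intervals of length $\lambda g$, where $k=\lfloor H/(\lambda g)\rfloor\to\infty$. For all $x\in J$ outside a set of measure $o(|J|)$, these intervals lie in $J$. For such $x$, Corollary \ref{variance} and the triangle inequality show that the root mean square of $|\cM\cap(x,x+H]|-H/g$ is $\ll\lambda^{-1/2}H/g$. Since $\lambda$ is arbitrary, the second statement follows.

For the first statement we may assume that $H\le N$. Divide $[\eps X,(1-\eps)X]$ into admissible intervals of equal length. The second statement holds for every choice of $J=J_N$, so it holds uniformly over these intervals. Now let $\eps\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Erd} P. Erd\H{o}s, \emph{An asymptotic inequality in the theory of numbers} (Russian), Vestnik Leningrad. Univ. \textbf{15} (1960), no. 13, 41--49.

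\bibitem{For} K. Ford, \emph{The distribution of integers with a divisor in a given interval}, Ann. of Math. (2) \textbf{168} (2008), 367--433.

\bibitem{FKR} T. Freiberg, P. Kurlberg and L. Rosenzweig, \emph{Poisson distribution for gaps between sums of two squares and level spacings for toral point scatterers}, Commun. Number Theory Phys. \textbf{11} (2017), 837--877.

\bibitem{Gal} P. X. Gallagher, \emph{On the distribution of primes in short intervals}, Mathematika \textbf{23} (1976), 4--9.

\bibitem{Gou} \'E. Goudout, \emph{Th\'eor\`eme d'Erd\H{o}s--Kac dans presque tous les petits intervalles}, arXiv:1603.05809.

\bibitem{GS} B. Green and M. Sawhney, \emph{The proportion of permutations fixing a $k$-set}, arXiv:2604.28116.

\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

\bibitem{Hei} J. Heimrath, \emph{Poisson statistics for values of binary quadratic forms in short intervals}, arXiv:2611.32160.

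\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{Hux} M. N. Huxley, \emph{On the difference between consecutive primes}, Invent. Math. \textbf{15} (1972), 164--170.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications 53, American Mathematical Society, 2004.

\bibitem{Man} A. P. Mangerel, \emph{Divisor-bounded multiplicative functions in short intervals}, arXiv:2108.11401.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. (2) \textbf{183} (2016), 1015--1056.

\bibitem{MR2} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals II}, arXiv:2007.04290.

\bibitem{OAI} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint (2026), \url{https://github.com/openai/math}.

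\bibitem{Pil} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

\bibitem{RV} M. Rudelson and R. Vershynin, \emph{Sampling from large matrices: an approach through geometric functional analysis}, J. ACM \textbf{54} (2007), Art. 21.

\bibitem{Sun} Y.-C. Sun, \emph{The critical-window profile for $d_k$ in short intervals}, arXiv:2401.08432.

\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{Ten} G. Tenenbaum, \emph{Sur la probabilit\'e qu'un entier poss\`ede un diviseur dans un intervalle donn\'e}, Compositio Math. \textbf{51} (1984), 243--263.

\bibitem{Tro1} J. A. Tropp, \emph{Norms of random submatrices and sparse approximation}, C. R. Math. Acad. Sci. Paris \textbf{346} (2008), 1271--1274.

\bibitem{Tro2} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

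\bibitem{Wal} M. N. Walsh, \emph{Shifted convolutions of divisor functions}, arXiv:2610.40439.

\end{thebibliography}

\end{document}
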